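# Learning Fourier-Sparse Polynomials from Random Examples in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A real function of $p$ binary variables is Fourier-sparse if it is a linear combination of at most $s$ parities, or interactions, of arbitrary order. Such functions are easy to reconstruct from chosen inputs. From independent uniform examples, the available algorithms take time exponential in $p$ or in $s$, even when the responses are exact. We give an algorithm that recovers every such function in time $p^{O(\log s)}$, with no condition on its coefficients or its degree. A smaller order of exponent would improve on all known algorithms for learning juntas. For randomly perturbed coefficients, a second algorithm runs in time polynomial in $p$ and $s$ and uses $O(ps\log(ps))$ examples. This answers a question of Kocaoglu, Shanmugam, Dimakis and Klivans in their smoothed model. Both algorithms work modulo powers of two and tolerate response errors of size $2^{-\mathrm{poly}(s)}$. We also show that exponentially small errors are necessary if learning parity with noise is subexponentially hard.

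## 1 Introduction

A response that depends on $p$ two-level factors can always be expanded in main effects and interactions. There are $2^p$ such terms, and a natural structural assumption is that only $s$ of them are active. Identifying the active terms is known in learning theory as learning a sparse polynomial on $\{-1,1\}^p$, and in signal processing as computing a sparse Walsh–Hadamard transform. When the inputs can be chosen, the problem has polynomial-time solutions (Kushilevitz and Mansour 1993; Amrollahi et al. 2019; Cheraghchi and Lyu 2026). These methods rely on inputs that are related to one another, for example by lying in a common affine subspace.

Independent random inputs have no such structure. Compressed sensing shows that $s\cdot\mathrm{poly}(p)$ of them determine the function (Stobbe and Krause 2012; see also Negahban and Shah 2012; Haviv and Regev 2016), but the associated convex program has $2^p$ variables. The method of Andoni et al. (2014) is for continuous inputs and bounded degree. The closest work is that of Kocaoglu et al. (2014). Their algorithm runs in time $\mathrm{poly}(p,2^s)$ when the maximum of the function determines the signs of all active terms. This condition holds for randomly perturbed coefficients, for positive coefficients, and for linearly independent parities.

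Two gaps remain. For general coefficients, the only bounds we know of are $2^{O(p)}$ and an elementary $p^{O(s)}$. For perturbed coefficients, the algorithm of Kocaoglu et al. needs on the order of $p2^s$ observations. They ask whether the sample size of compressed sensing can be attained with running time polynomial in $p$.

We close both gaps by using the fact that a parity of any order is a polynomial of degree less than $K$ modulo $2^K$. There are three main results. First, every $s$-sparse function can be recovered from uniform examples in time $p^{O(\log s)}$ (Theorem 1). The time is polynomial when the active parities are linearly independent or random. Second, for any active set with perturbed coefficients, $O(ps\log(ps))$ observations and $\mathrm{poly}(p,s)$ time suffice (Theorem 2). Third, the high accuracy that these algorithms demand of the responses is unavoidable under a standard hardness assumption (Theorem 3).

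Section 2 sets up the model. Section 3 develops the two selection procedures for exact rational data, and Section 4 extends them to real coefficients and inexact responses. Section 5 treats the computational limits, and Section 6 lists open questions. All proofs are in the Supplementary Materials.

## 2 Background and Motivation

### 2.1 Review of Sparse Polynomials on the Cube

We code the factor levels as $\mathbf x=(x_1,\dots,x_p)\in\{0,1\}^p$. For $a\in\{0,1\}^p$, the parity $\chi_a(\mathbf x)=(-1)^{a\cdot\mathbf x}$ is the interaction of the factors $j$ with $a_j=1$. The unknown function is
$$f_\beta=\sum_{a\in A}\beta_a\chi_a,\qquad \beta\in\mathbb R^A,\quad 1\le |A|\le s,$$
where only the bound $s\ge2$ is known. We observe
$$y_i=f_\beta(\mathbf x_i)+\xi_i,\qquad |\xi_i|\le\eta,\qquad i=1,\dots,n. \tag{1}$$
The design points $\mathbf x_i$ are independent and uniform. The errors are arbitrary subject to the known bound $\eta\ge0$, and they include any rounding of the responses. The $y_i$ and $\eta$ are rational numbers of at most $L$ bits. Running times count bit operations.

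Let $Z=(\chi_a(\mathbf x_i))$ be the unknown $n\times|A|$ model matrix, with column space $\mathrm{col}(Z)$. Throughout,
$$\ell=\lfloor\log_2s\rfloor,\qquad H=s^s,\qquad N_r=\sum_{j\le r}\binom pj,\qquad 0<\delta\le\tfrac12 .$$
Every minor of $Z$ has absolute value at most $H$. For $\mathcal C\subseteq\{0,1\}^p$, let $U_{\mathcal C}$ be the rational span of $\{\chi_a:a\in\mathcal C\}$. Write $\mathbf x^S=\prod_{j\in S}x_j$, and let $\mathcal P_r$ be the rational span of the $\mathbf x^S$ with $|S|\le r$. This is also the span of the $N_r$ parities of order at most $r$.

### 2.2 Motivation from a Single Parity

One parity can be learned from exact responses by Gaussian elimination over $\mathbb F_2$ (Helmbold et al. 1992). The same method learns a polynomial of degree $r$ over $\mathbb F_2$ in time $p^{O(r)}$. Each level set of $f_\beta$ is determined by $s$ parities, so its indicator has degree at most $s$ over $\mathbb F_2$. This gives the bound $p^{O(s)}$ mentioned above.

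If $f_\beta$ takes only the values $0$ and $1$, its degree over $\mathbb F_2$ is at most $\log_2s$ (Bernasconi and Codenotti 1999). The Boolean-valued case is therefore already quasi-polynomial. A real-valued function, however, may take $2^s$ values, and its level sets need not have small degree. Treating the other terms as noise while looking for one parity leads to learning parity with noise, for which the best known running time is $2^{O(p/\log p)}$ (Blum et al. 2003). We will separate the terms by using the low-order binary digits of the responses.

## 3 The Proposed Method: Modular Lifting

Section 3.1 describes what a random design retains modulo powers of two. Section 3.2 uses this to decode one exact response vector. Section 3.3 gives a faster procedure for the case in which all of $\mathrm{col}(Z)$ is available.

### 3.1 Parities Modulo Powers of Two

For a rational number $c$, let $v(c)$ be the exponent of $2$ in $c$, with $v(0)=\infty$. For a rational vector, or a rational-valued function on the cube, $v$ denotes the minimum over its entries. Let $\mathcal O=\{c\in\mathbb Q:v(c)\ge0\}$ be the ring of fractions with odd denominator. Its elements can be reduced modulo $2^K$.

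We call the design *faithful* for a rational space $U$ of functions if
$$\min_i v\big(h(\mathbf x_i)\big)=v(h)\qquad\text{for all }h\in U.$$
In that case, restriction to the design is injective on $U$.

**Proposition 1.** *Let $1\le|\mathcal C|\le M$. If $n\ge M\ln(M/\delta)$, the design is faithful for $U_{\mathcal C}$ with probability at least $1-\delta$.*

Expanding $\chi_a(\mathbf x)=\prod_j(1-2a_jx_j)$ gives
$$f_\beta(\mathbf x)=\sum_{S\subseteq\{1,\dots,p\}}(-2)^{|S|}\mu_S(\beta)\,\mathbf x^S,\qquad \mu_S(\beta)=\sum_{a\in A}\beta_a\,a^S. \tag{2}$$
This identity is classical in the study of divisible codes (Ward 1990), and its linear term has been used to attack Hamming-weight leakage (Belaïd et al. 2014). If $\beta\in\mathcal O^A$, the terms with $|S|\ge K$ vanish modulo $2^K$. For integer coefficients bounded by $W$, a single fit with $2^K>2sW$ therefore predicts $f_\beta$ in time $p^{O(\log(sW))}$. That bound is exponential in the bit length of the coefficients. Our modulus will depend on $A$ alone.

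Define the *separation degree* $d(A)$ as the least $d\ge0$ for which the vectors $(a^S)_{|S|\le d}$, $a\in A$, are linearly independent over $\mathbb F_2$. It cannot increase on passing to a subset of $A$.

**Proposition 2.** *We have $d(A)\le\ell$. If $d\ge d(A)$, then every nonzero $\gamma\in\mathbb Q^A$ satisfies*
$$v(\gamma)\le v(f_\gamma)\le v(\gamma)+d .$$
*If the design is faithful for $\mathcal P_d$, the same bounds hold for $v(Z\gamma)$, and $Z$ has full column rank.*

Thus cancellation among $s$ parities hides at most $\log_2 s$ binary digits. For Boolean functions on the whole cube, this is the granularity phenomenon of Gopalan et al. (2011).

### 3.2 The Proposed Lifting Procedure

For $\gamma\in\mathcal O^A$, the residue of $\mu_S(\gamma)$ modulo $2$ depends only on the set of terms with odd coefficients. Recovering a set from such residues is syndrome decoding of a Reed–Muller code. The next lemma is due to Kopparty and Potukuchi (2018), building on Saptharishi et al. (2017). We include a short proof.

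**Lemma 1.** *Let $B\subseteq\{0,1\}^p$ satisfy $d(B)\le d$. From the residues $\sum_{a\in B}a^S \bmod 2$ for $|S|\le2d+1$, one can compute $B$ deterministically in time polynomial in $N_{2d+1}$.*

Suppose that we are given a rational vector $\hat y=Z\gamma$ and a number $d$ with $d(A)\le d\le\ell$. The following procedure extracts one binary digit of every coefficient per round, in the manner of the lifting method of Dixon (1982) for linear systems with a known matrix.

1. Let $D$ be a common denominator of the entries of $\hat y$. Set $r=2^dD\hat y$ and $\hat A=\emptyset$.
2. If $\hat y$ is a linear combination of the columns $(\chi_a(\mathbf x_i))_i$ with $a\in\hat A$, return that combination.
3. Solve the congruences $\sum_{|S|\le2d+1}u_S\,\mathbf x_i^S\equiv r_i \pmod{2^{2d+2}}$, $i=1,\dots,n$.
4. Apply Lemma 1 to the residues $u_S/2^{|S|}\bmod 2$, obtaining a set $B$.
5. Add $B$ to $\hat A$, replace each $r_i$ by $\frac12\big(r_i-\sum_{a\in B}\chi_a(\mathbf x_i)\big)$, and return to step 2.

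**Example 1.** Let $f=\chi_a+\chi_b+2\chi_c$ with $a,b,c$ distinct, so that $d(A)=1$. Whatever the orders of the three interactions, $f$ is a cubic polynomial modulo $16$. Its coefficients reveal $a^S+b^S\bmod2$ for $|S|\le3$, and Lemma 1 returns $\{a,b\}$. Subtracting these two terms and halving leaves $\chi_c$.

**Proposition 3.** *If the design is faithful for $\mathcal P_{2d+1}$, the procedure returns exactly the nonzero terms of $f_\gamma$. Its running time is polynomial in $n$, $s$ and the bit length of $\hat y$.*

### 3.3 Adaptive Features for a Known Column Space

The cost of step 3 comes from fitting all monomials of degree at most $2d+1$. When $\mathrm{col}(Z)$ is known, a much smaller set of features can be built adaptively. Let $\mathbf x_{\le j}=(x_1,\dots,x_j,0,\dots,0)$, and let $\partial_jg(\mathbf x)=g(\mathbf x\oplus e_j)-g(\mathbf x)$, where $\oplus$ is addition modulo $2$. Telescoping gives
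$$g(\mathbf x)=g(0)+\sum_{j=1}^p x_j\,(\partial_jg)(\mathbf x_{\le j-1}). \tag{3}$$
Once the differences of $g$ lie in the span of functions already learned, $g$ is linear in the products of those functions with single factors. Moreover, $\partial_j\chi_a=-2a_j\chi_a$. Repeated differences therefore vanish modulo $2^K$, which gives the recursion a starting point.

All of these features lie in $U_{A^+}$, where
$$A^+=\{a_{\le j-1}+be_j:\ a\in A,\ 1\le j\le p,\ b\in\{0,1\}\},\qquad |A^+|\le2ps .$$

**Proposition 4.** *If the design is faithful for $U_{A^+}$, then $A$ can be computed in polynomial time from the design and any rational spanning set of $\mathrm{col}(Z)$.*

## 4 Parameter Estimation

### 4.1 Rounding and Stability

Divisibility has no meaning for real coefficients, and it is destroyed by arbitrarily small errors. We therefore first replace $y$ by a nearby rational vector that lies exactly in $\mathrm{col}(Z)$. This can be done without knowing $Z$.

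**Lemma 2.** *There is an integer $Q=2^{O(s^2\log s)}$, depending only on $s$, with the following property. Suppose that $\|y-Z\beta\|_\infty\le\eta$, where $\eta>0$, $\beta$ is real, and $Z$ is any $\pm1$ matrix with at most $s$ columns. From $y$, $s$ and $\eta$, one can compute in time $\mathrm{poly}(n,s,L)$ integer vectors $w_1,\dots,w_T\in\mathrm{col}(Z)$ and a rational linear combination $\hat y$ of them such that*
$$\|w_t\|_\infty\le Q\ \text{ for all }t,\qquad \|\hat y-y\|_\infty\le Q\eta .$$

The proof adapts the iterated Diophantine approximation of Frank and Tardos (1987). We apply lattice reduction to only $O(s\log s)$ adaptively chosen responses, which makes $Q$ independent of $n$. Related uses of lattice reduction include the hidden subset sum problem (Nguyen and Stern 1999) and regression with very small noise (Gamarnik and Zadik 2018; Song et al. 2021).

### 4.2 Arbitrary Coefficients

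The first estimator applies the lifting procedure to the vector $\hat y$ of Lemma 2, or to $y$ itself when $\eta=0$.

**Theorem 1.** *Let $0\le d\le\ell$, $N=N_{2d+1}$ and $n\ge N\ln(N/\delta)$. With probability at least $1-\delta$ over the design, the following holds simultaneously for all $A$ with $|A|\le s$ and $d(A)\le d$, all $\beta\in\mathbb R^A$, and all errors allowed in (1). In time $\mathrm{poly}(n,s,L)$, the estimator returns a vector $\hat\beta$ supported in $A$ with*
$$\|\hat\beta-\beta\|_\infty\le H(Q+1)\eta=2^{O(s^2\log s)}\eta . \tag{4}$$
*The choice $d=\ell$ covers every $s$-sparse function, and gives running time $p^{O(\log s)}\,\mathrm{poly}(L,\log(1/\delta))$.*

The estimator selects no inactive term, and it selects every active term whose coefficient exceeds the bound (4) in absolute value. With exact responses it returns $f_\beta$ exactly. Since $N_r\le(ep/r)^r$ for $1\le r\le p$, its running time for fixed $\delta$ is $2^{o(p)}\mathrm{poly}(L)$ whenever $s=2^{o(p)}$.

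**Corollary 1.** *The conclusion of Theorem 1 holds with running time $\mathrm{poly}(p,s,L,\log(1/\delta))$, for arbitrary coefficients, in the following two cases.*

*(a) The vectors in $A$ are linearly independent over $\mathbb F_2$.*

*(b) The set $A$ consists of $s\le2^{p/4}$ independent uniform vectors, and an event of probability at most $2^{-p/4}$ is excluded.*

**Remark 1.** Theorem 1 uses only faithfulness for $\mathcal P_r$ with $r=2d+1$. This means that no nonzero multilinear polynomial of degree at most $r$ over $\mathbb F_2$ vanishes on the design. Suppose that the design points are independent and that each $\Pr(x_j=1\mid x_1,\dots,x_{j-1})$ lies in $[\rho,1-\rho]$. Such a polynomial is then nonzero with probability at least $\rho^r$. This follows by induction on $p$: either both restrictions of $x_1$ are nonzero, or one is zero and the other has smaller degree. By a union bound, the theorem holds for these designs with $n\ge\rho^{-r}(N+\ln(1/\delta))$.

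### 4.3 Perturbed Coefficients

If the coefficients satisfy no approximate integer relation of moderate size, the vectors $w_t$ span all of $\mathrm{col}(Z)$. The second estimator passes them to Proposition 4 and then solves $Z\hat\beta=\hat y$.

**Theorem 2.** *There is an absolute constant $C$ such that the following holds. Fix any $A$ with $|A|\le s$. Let the $\beta_a$ be independent, each with a density bounded by $\phi$. Suppose that*
$$n\ge2ps\ln(2ps/\delta),\qquad 0<\eta\le\delta\,\phi^{-1}\,2^{-Cs^4\log s}.$$
*With probability at least $1-2\delta$, the second estimator returns $A$ and a vector $\hat\beta$ satisfying (4), in time $\mathrm{poly}(n,L)$.*

For example, the theorem applies to arbitrary coefficients perturbed by independent $N(0,\sigma^2)$ variables with $\sigma\le1$. It is then enough to record the responses to $\mathrm{poly}(s)+\log_2(1/(\sigma\delta))$ binary places. Compared with Kocaoglu et al. (2014), both the sample size and the running time drop from exponential to polynomial in $s$. Our algorithm needs more digits of each response than theirs does, although still only polynomially many.

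## 5 Computational Limits

### 5.1 The Exponent

A $k$-junta, that is, a function of $k$ unknown factors, has at most $2^k$ active terms. An algorithm for exact responses with running time $g(s)\,p^{o(\log s)}$, for any function $g$, would therefore learn $k$-juntas in time $g(2^k)\,p^{o(k)}$. This connection is noted by Kocaoglu et al. (2014) and Haviv and Regev (2016). The known junta algorithms take time $p^{\Omega(k)}$ (Mossel et al. 2004; Valiant 2015). If that order is necessary, the exponent in Theorem 1 is optimal up to a constant factor.

### 5.2 The Accuracy of the Responses

In the decision form of learning parity with noise (LPN), one receives independent pairs $(\mathbf x,b)$ with $\mathbf x$ uniform. Either $b$ is an independent uniform sign, or $b=\chi_a(\mathbf x)e$ for a uniformly chosen secret $a$ and independent signs $e$ with $\Pr(e=-1)=1/4$. The advantage of a test is the difference between its acceptance probabilities in the two cases.

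**Theorem 3.** *Let $k\ge20$ and $J\ge1$ be integers, and put $s=kJ$ and $\eta=k2^{-J-1}$. Suppose that an algorithm uses $n$ observations and time $t$, and achieves $\|\hat\beta-\beta\|_\infty\le1/8$ with probability at least $2/3$ in every model (1) with $\|\beta\|_1\le k$ and responses of $O(s)$ bits. Then there is a test for LPN in dimension $p$ that uses $n'=n+640k^2$ samples, runs in expected time $\mathrm{poly}(t,n,p,s)$, and has advantage at least*
$$\frac1{2s}-4n'e^{-k/200}.$$

Fix $0<\alpha<1$, and take $k=\lceil p^{\alpha/2}\rceil$ and $J=\lfloor p/k\rfloor$. Suppose that no test for LPN achieves inverse-polynomial advantage in time $2^{p^{o(1)}}$. Then no algorithm with that running time handles sparsity bound $s=p$ and errors of size $2^{-s^{1-\alpha}}$. In particular, the factor in (4) cannot be reduced to $2^{s^{1-\Omega(1)}}$ by a quasi-polynomial algorithm.

## 6 Discussion

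With sufficiently accurate responses, every Fourier-sparse function can be learned from random examples in time $p^{O(\log s)}$. Perturbing the coefficients reduces the time to a polynomial and the sample size to nearly $ps$. These are results about computational complexity, and Theorem 3 indicates that they do not extend to data with ordinary measurement noise.

Several questions remain. First, we do not obtain worst-case time $g(s)\,\mathrm{poly}(p)$, which Kocaoglu et al. (2014) also pose and which contains the junta problem. Second, the sample size in Theorem 1 is quasi-polynomial, and we do not know whether polynomially many observations suffice at the same running time. Third, the number of digits that must be lost lies between about $s$ and $s^2\log s$. Finally, the argument depends on a single prime, and it does not cover a mixture of two-level and three-level factors.

---

# Supplementary Materials

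We use three standard polynomial-time routines.

- Lattice reduction finds, in a rational lattice of rank $k+1$, a nonzero vector at most $2^{k/2}$ times as long as a shortest one (Lenstra et al. 1982).
- Smith and Hermite normal forms give generators for the solutions of a system of linear congruences, and a basis for the integer points of a rational subspace (Kannan and Bachem 1979).
- Rational reconstruction recovers an element of $\mathcal O$ from its residue modulo $2^K$, provided that its numerator and denominator have absolute value at most $R$ and $2^K>2R^2$ (Wang et al. 1982).

### Proof of Proposition 1

Let $W$ be the $\mathbb F_2$-space of reductions modulo $2$ of the $\mathcal O$-valued functions in $U_{\mathcal C}$. Functions with independent reductions are independent over $\mathbb Q$, so $\dim W\le M$. Since $\chi_a(\mathbf x\oplus\mathbf t)=\chi_a(\mathbf t)\chi_a(\mathbf x)$, the space $W$ is invariant under translations.

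Choose a set $I$ of $\dim W$ points such that restriction to $I$ is injective on $W$. Every translate $I\oplus\mathbf t$ has the same property. Let $W'\subseteq W$ have dimension $r$, and let $E$ be the set of points at which some member of $W'$ is nonzero. Injectivity forces $|E\cap(I\oplus\mathbf t)|\ge r$ for every $\mathbf t$. Averaging over $\mathbf t$ shows that a uniform point lies in $E$ with probability at least $r/M$.

Let $r_i$ be the dimension of the subspace of $W$ that vanishes at $\mathbf x_1,\dots,\mathbf x_i$. The preceding bound gives $\mathbb E r_{i+1}\le(1-1/M)\mathbb E r_i$. Hence
$$\Pr(r_n>0)\le Me^{-n/M}\le\delta .$$
Suppose that $r_n=0$, and let $h\in U_{\mathcal C}$ be nonzero. The reduction of $2^{-v(h)}h$ is a nonzero member of $W$, so it is nonzero at some design point. This is faithfulness. ∎

### Proof of Proposition 2

Let $B\subseteq A$ be nonempty. While more than one point remains, choose a coordinate that is not constant on the remaining points and keep the smaller of the two parts. After at most $\ell$ steps, one point remains. The indicator of these coordinate conditions is a polynomial of degree at most $\ell$ whose sum over $B$ is $1$. Thus $\sum_{a\in B}(a^S)_{|S|\le\ell}\ne0$ over $\mathbb F_2$. Since $B$ was arbitrary, $d(A)\le\ell$.

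For the inequalities, scale $\gamma$ so that $v(\gamma)=0$. The lower bounds are immediate. The set of $a$ with $\gamma_a$ odd is nonempty. Since $d\ge d(A)$, some $\mu_S(\gamma)$ with $|S|\le d$ is odd.

Let $P\in\mathcal P_d$ be the truncation of (2), with coefficients $\gamma$, to degree $d$. Then $f_\gamma\equiv P\pmod{2^{d+1}}$ at every point, and some coefficient of $P$ has valuation at most $d$. The coefficients of a multilinear polynomial are integer combinations of its values on $\{0,1\}^p$. Hence $v(P(\mathbf x))\le d$ at some point $\mathbf x$, and there $v(f_\gamma(\mathbf x))\le d$ as well. Under faithfulness, this point can be taken in the design. In particular, $Z\gamma\neq0$. ∎

### Proof of Lemma 1

Work over $\mathbb F_2$, and write $m_S=\sum_{a\in B}a^S$. Let $E$ be the matrix with columns $E_a=(a^S)_{|S|\le d}$ for $a\in B$, and let $D_j=\mathrm{diag}(a_j)_{a\in B}$. From the data we can form
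$$G=(m_{S\cup S'})_{|S|,|S'|\le d}=EE^\top,\qquad G_j=(m_{S\cup S'\cup\{j\}})_{|S|,|S'|\le d}=ED_jE^\top .$$
The matrix $E$ is injective, so $E^\top$ is surjective. It follows that $\mathrm{col}(G)=\mathrm{col}(E)$ and $\ker G=\ker E^\top\subseteq\ker G_j$. In particular, $B$ is empty exactly when $G=0$.

The rule $\Pi_j(Gz)=G_jz$ therefore defines a computable linear operator on $\mathrm{col}(E)$, and $\Pi_jE_a=a_jE_a$. Split $\mathrm{col}(E)$ into the eigenspaces of $\Pi_1$, split each nonzero part by $\Pi_2$, and continue through $\Pi_p$. There are at most $|B|\le N_d$ nonzero parts at each stage. The eigenvalue sequences of the final parts are exactly the elements of $B$. ∎

### Proof of Proposition 3

By Proposition 2, $Z$ has full column rank. Thus $\gamma$ is unique and rational. Faithfulness also implies that the matrix $(\mathbf x_i^S)_{i,\,|S|\le2d+1}$ has full column rank modulo $2$. It has a square submatrix of order $N_{2d+1}$ with odd determinant. The congruences in step 3 therefore have at most one solution, which is found by inverting that submatrix modulo $2^{2d+2}$.

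We claim that at the start of round $t=0,1,\dots$, the vector $r$ is integral and equals $Z\gamma^{(t)}$ for some $\gamma^{(t)}\in\mathcal O^A$. Initially $\gamma^{(0)}=2^dD\gamma$ and $v(r)\ge d$, so Proposition 2 gives $v(\gamma^{(0)})\ge0$.

Suppose that the claim holds in round $t$. By (2), step 3 has the solution
$$u_S\equiv(-2)^{|S|}\mu_S(\gamma^{(t)})\pmod{2^{2d+2}}.$$
Since $|S|\le2d+1$, this determines $\mu_S(\gamma^{(t)})$ modulo $2$. That residue equals $\sum_{a\in B_t}a^S$, where $B_t=\{a:\gamma^{(t)}_a\text{ is odd}\}$. Since $d(B_t)\le d$, step 4 returns $B_t$. Step 5 then replaces $\gamma^{(t)}$ by
$$\gamma^{(t+1)}=\tfrac12\big(\gamma^{(t)}-\mathbf 1_{B_t}\big)\in\mathcal O^A .$$
The new entries of $r$ lie in both $\frac12\mathbb Z$ and $\mathcal O$, so they are integers. This proves the claim.

Zero coordinates of $\gamma$ remain zero and never enter $\hat A$. A nonzero coordinate is halved until it becomes odd, so it enters $\hat A$ in round $v(\gamma_a^{(0)})$. Let $r^{(0)}$ be the initial value of $r$. By Cramer's rule, $\gamma_a^{(0)}$ is a ratio of integers whose numerator has absolute value at most $H\|r^{(0)}\|_\infty$. All nonzero coordinates have therefore entered by round $\log_2(H\|r^{(0)}\|_\infty)$.

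Because $Z$ has full column rank, step 2 succeeds exactly when they have all entered, and it then returns $\gamma$. The entries of $r$ never exceed $\max(\|r^{(0)}\|_\infty,s)$ in absolute value, and $N_{2d+1}\le n$. The running time follows. ∎

### Proof of Proposition 4

The space $U_{A^+}$ contains $U_A$ and the constants. It also contains $x_j\,g(\mathbf x_{\le j-1})$ for every $g\in U_A$, since
$$x_j\,\chi_a(\mathbf x_{\le j-1})=\tfrac12\big(\chi_{a_{\le j-1}}(\mathbf x)-\chi_{a_{\le j-1}+e_j}(\mathbf x)\big).$$
By faithfulness, $|A|=\dim\mathrm{col}(Z)$ is known. In this proof we may therefore take $s=\max(2,|A|)$.

*Step 1: an integral basis.* Compute a basis of the lattice $\mathrm{col}(Z)\cap\mathbb Z^n$. Its vectors are the restrictions to the design of functions $g_1,\dots,g_{|A|}$ that form a basis of $U_A$. Let $\Lambda$ be the set of $\mathcal O$-valued functions in $U_A$. Faithfulness gives $g_l\in\Lambda$ for every $l$. Conversely, every member of $\Lambda$ has an odd multiple that is integral on the design. Hence $\Lambda$ is the $\mathcal O$-span of the $g_l$.

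Let $b$ bound the absolute values of the entries of the basis vectors. Apply Cramer's rule to an invertible square submatrix of $Z$ of order $|A|$. It shows that every value of every $g_l$ on the cube is a fraction whose numerator and denominator have absolute value at most $sHb$. Let $K$ be least with $2^K>2(sHb)^2$. It is enough to compute any required value modulo $2^K$.

*Step 2: the recursion.* Let $\bar\Lambda$ be the set of reductions modulo $2^K$ of the functions in $\Lambda$. Let $\bar U$ be the corresponding set for the $\mathcal O$-valued functions in $U_{A^+}$. By faithfulness, two members of $\bar U$ that agree on the design agree everywhere.

Put $\mathcal M_0=\{0\}$. Given $\mathcal M_t$, let $\mathcal F_t\subseteq\bar U$ be the span over $\mathbb Z/2^K\mathbb Z$ of
$$1\quad\text{and}\quad x_j\,g(\mathbf x_{\le j-1}),\qquad g\in\mathcal M_t,\ 1\le j\le p,$$
and put $\mathcal M_{t+1}=\mathcal F_t\cap\bar\Lambda$.

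We claim that $\mathcal M_t$ contains every $g\in\bar\Lambda$ all of whose $t$-fold differences vanish. This is clear for $t=0$. Each $\partial_j$ maps $\bar\Lambda$ into itself. If all $(t+1)$-fold differences of $g$ vanish, then every $\partial_jg$ lies in $\mathcal M_t$ by induction, and (3) gives $g\in\mathcal F_t$. This proves the claim.

By Proposition 2, the coefficients of a member of $\Lambda$ in the basis $\{\chi_a\}$ have valuation at least $-\ell$. Each difference multiplies each coefficient by $0$ or $-2$. All $(K+\ell)$-fold differences therefore vanish modulo $2^K$, and $\mathcal M_{K+\ell}=\bar\Lambda$.

*Step 3: computing the recursion.* Let
$$X=\{(\mathbf x_i)_{\le j}:\ 1\le i\le n,\ 0\le j\le p\}.$$
This set contains the design and is closed under taking prefixes. We store generators of $\mathcal M_t$ by their tables of values on $X$. These tables determine the tables of generators of $\mathcal F_t$.

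A combination of the generators of $\mathcal F_t$ lies in $\bar\Lambda$ if and only if it agrees on the design with a combination of the $g_l$. This holds because both combinations belong to $\bar U$. Solving one homogeneous system of congruences thus gives generators of $\mathcal M_{t+1}$, together with their tables.

Discard each generator that lies in the span of its predecessors, which can be tested on the design. Since $|\bar\Lambda|\le2^{Ks}$, at most $Ks$ generators remain. After $K+\ell$ rounds, express each $g_l$ on the design in terms of the final generators. This gives its table on $X$ modulo $2^K$, and rational reconstruction gives the exact table.

*Step 4: reading off the parities.* We interpolate one variable at a time, as in Zippel (1979). Let $A_j=\{a_{\le j}:a\in A\}$, so that $A_0=\{0\}$ and $A_p=A$. Suppose that $A_{j-1}$ is known. The functions $\mathbf x\mapsto g_l(\mathbf x_{\le j})$ span $U_{A_j}$, and their values on the design are known from Step 3. Moreover,
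$$A_j\subseteq A_{j-1}\cup(A_{j-1}+e_j)\subseteq A^+ .$$
The middle set gives at most $2s$ candidate parities, and they are linearly independent on the design. Expand each $g_l(\mathbf x_{\le j})$ in these candidates by solving a rational linear system. Then $A_j$ consists of the candidates that receive a nonzero coefficient for some $l$. After $p$ such stages we have $A$. All four steps take polynomial time. ∎

### Proof of Lemma 2

Let $\langle c\rangle$ denote the distance from $c$ to the nearest integer, and let $z_i$ be the $i$th row of $Z$. Set
$$k_0=\Big\lceil s+\frac s2\log_2s\Big\rceil,\qquad \kappa=2k_0^2H^2,\qquad \tau=\frac1{4(s+1)H},\qquad \theta=\frac{\tau}{3\kappa},$$
$$M=\frac{2^{k_0}(s+1)}{\theta},\qquad Q=M^{s+1}.$$
Then $M$ is an integer with $\log M=O(s\log s)$, so $Q$ has the stated size. In Steps 1–3, assume that $\|y\|_\infty\le1$ and $\eta\le1/Q$.

*Step 1: a multiplier for a few responses.* Let $I\subseteq\{1,\dots,n\}$ have size $k\le k_0$. By Dirichlet's theorem, there is an integer $1\le q_0\le M^s$ with $\langle q_0\beta_a\rangle\le1/M$ for all $a$. Hence, for all $i$,
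$$\langle q_0y_i\rangle\le s/M+M^s/Q=(s+1)/M .$$
Consider the lattice of vectors $\big(q/Q,\,(qy_i-m_i)_{i\in I}\big)$ with $q,m_i\in\mathbb Z$. It has rank $k+1$ and contains a nonzero vector of length at most $\sqrt{k+1}\,(s+1)/M$. Since $k+1\le2^k$, lattice reduction finds a nonzero vector of length at most $\theta<1$. Its multiplier $q$ is nonzero, and we may take it positive. Thus $1\le q\le\theta Q$, and
$$|qy_i-qz_i\cdot\beta|\le\theta\quad\text{for all }i,\qquad \langle qz_i\cdot\beta\rangle\le2\theta\quad\text{for }i\in I. \tag{A.1}$$

*Step 2: a multiplier for all responses.* Let $\mathcal L_I$ be the integer span of $\{z_i:i\in I\}$. We first show that any row $z_j\in\mathcal L_I$ can be written as $\sum_{i\in I}\lambda_iz_i$ with integer coefficients and $\|\lambda\|_1\le\kappa$.

Choose a maximal linearly independent set of rows indexed by $I_0\subseteq I$, and a nonzero minor $\Delta$ of order $|I_0|$ of these rows. By Cramer's rule, $\Delta z_i\in\mathcal L_{I_0}$ for every $i\in I$. We may therefore reduce the coefficients outside $I_0$ to lie between $0$ and $|\Delta|\le H$. The remaining vector $z_j-\sum_{i\in I\setminus I_0}\lambda_iz_i$ has entries of absolute value at most $2k_0H$. By Cramer's rule again, its coefficients on $I_0$ have absolute value at most $2k_0H^2$. This gives $\|\lambda\|_1\le\kappa$. By (A.1),
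$$z_j\in\mathcal L_I\quad\Longrightarrow\quad\langle qy_j\rangle\le2\kappa\theta+\theta\le\tau. \tag{A.2}$$

Start with $I=\emptyset$ and compute $q$ as in Step 1. If some $j$ has $\langle qy_j\rangle>\tau$, add $j$ to $I$ and recompute $q$. By (A.2), each addition strictly enlarges $\mathcal L_I$.

At most $s$ additions increase the rank, and each of them multiplies the covolume by at most $\sqrt s$. Every other addition divides the covolume by at least $2$. A sublattice of $\mathbb Z^s$ has covolume at least $1$ in its span. There are therefore at most $k_0$ additions. We end with an integer $1\le q\le\theta Q$ such that $\langle qy_j\rangle\le\tau$ for every $j$.

*Step 3: rounding into the column space.* Let $w$ be the nearest integer vector to $qy$. Then
$$\|w\|_\infty\le Q,\qquad \|y-w/q\|_\infty\le\tfrac12,\qquad \|w-qZ\beta\|_\infty\le2\tau .$$
Express each row of $Z$ in a fixed maximal independent set of rows. By Cramer's rule, the left kernel of $Z$ is spanned by integer vectors $\lambda$ with $\|\lambda\|_1\le(s+1)H$. For each of them,
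$$|\lambda\cdot w|=|\lambda\cdot(w-qZ\beta)|\le2\tau(s+1)H=\tfrac12 .$$
Since $\lambda\cdot w$ is an integer, it is zero. Hence $w\in\mathrm{col}(Z)$.

*Step 4: iteration.* For general $y$ and $\eta$, put $r=y$, and let $R$ be the least power of two that is at least $\max(1,\|y\|_\infty)$. While $R\ge Q\eta$, apply Steps 1–3 to $r/R$, replace $r$ by $r-Rw/q$, and halve $R$.

Throughout, $\|r\|_\infty\le R$ and $r$ is within $\eta$ of $\mathrm{col}(Z)$. The hypotheses of Steps 1–3 therefore hold in every round. At termination, $\hat y=y-r$ is a rational combination of the vectors $w$ produced, and $\|\hat y-y\|_\infty\le R<Q\eta$. There are $O(L)$ rounds, and each adds $O(L+\log Q)$ bits to the numbers stored. ∎

### Proof of Theorem 1

By Proposition 1, the design is faithful for $\mathcal P_{2d+1}$ with probability at least $1-\delta$. This event does not depend on $A$, $\beta$ or the errors. Assume that it occurs.

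Lemma 2, or the choice $\hat y=y$ when $\eta=0$, gives a rational $\hat y\in\mathrm{col}(Z)$ with $\|\hat y-Z\beta\|_\infty\le(Q+1)\eta$. By Proposition 3, the lifting procedure returns the unique $\hat\beta$ supported in $A$ with $Z\hat\beta=\hat y$.

By Proposition 2, $Z$ has an invertible square submatrix of order $|A|$. Its determinant is a nonzero integer, so Cramer's rule gives
$$\|\hat\beta-\beta\|_\infty\le s!\,\|Z(\hat\beta-\beta)\|_\infty\le H(Q+1)\eta .$$
The last assertion follows from $d(A)\le\ell$ and $N_{2\ell+1}\le(p+1)^{2\ell+1}$, on taking the smallest allowed $n$. ∎

### Proof of Corollary 1

In case (a), $d(A)\le1$ and $N_3=O(p^3)$.

For case (b), we argue as in Abbe et al. (2015). Write $b(j,d)=\sum_{i\le d}\binom ji$. For any set of at least $2^j$ points $a\in\mathbb F_2^p$, the vectors $(a^S)_{|S|\le d}$ span a space of dimension at least $b(j,d)$ (Keevash and Sudakov 2005; Ben-Eliezer et al. 2012).

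Take $j=\lfloor p/2\rfloor$, and let $d\ge1$ be least with $b(j,d)\ge s$. A span of fewer than $s$ such vectors then contains the vectors of fewer than $2^j$ points. Exposing the points of $A$ one at a time gives
$$\Pr\big(d(A)>d\big)\le s2^{j-p}\le2^{-p/4}.$$
Splitting the coordinates into two sets of size $j$ and at most one further coordinate gives $N_{d-1}\le2b(j,d-1)^2<2s^2$. Consequently,
$$N_{2d+1}\le(p+1)^3N_{d-1}^2\le4(p+1)^3s^4 .$$
Apply Theorem 1 with $\min(d,\ell)$. ∎

### Proof of Theorem 2

By Proposition 1, the design is faithful for $U_{A^+}$ with probability at least $1-\delta$. On this event, $Z$ has full column rank. If the vectors $w_t$ of Lemma 2 span $\mathrm{col}(Z)$, then Proposition 4 gives $A$, and (4) follows as in Theorem 1. It remains to bound the probability that they do not span.

Suppose that they do not. Choose $|A|$ rows of $Z$ that form an invertible matrix $Z_0$, and let a superscript $0$ denote restriction to these rows. The vectors $w_t^0$ span a proper subspace of $\mathbb Q^{|A|}$. By Cramer's rule, they are orthogonal to a nonzero integer vector $\lambda$ with $\|\lambda\|_\infty\le HQ^s$. In particular, $\lambda\cdot\hat y^0=0$.

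Put $u=Z_0^\top\lambda$ and $R=sHQ^s$. Then $u$ is a nonzero integer vector, and
$$\|u\|_\infty\le R,\qquad |u\cdot\beta|=|\lambda\cdot(Z_0\beta-\hat y^0)|\le R(Q+1)\eta. \tag{A.3}$$

Now fix a nonzero integer vector $u$, and condition on all coordinates of $\beta$ except one with $u_a\ne0$. The second inequality in (A.3) has probability at most $2\phi R(Q+1)\eta$. The probability that some nonzero integer vector satisfies (A.3) is therefore at most
$$(2R+1)^s\cdot2\phi R(Q+1)\eta=2^{O(s^4\log s)}\phi\eta .$$
This is at most $\delta$ when $C$ is large enough. The event just bounded depends only on $\beta$, so the bound holds however the errors are chosen. ∎

### Proof of Theorem 3

*Step 1: simulating a shifted sum from a noisy sign.* For $b\in\{-1,1\}$, let $P_b$ be the law of $w=2b+\epsilon_1+\dots+\epsilon_k$, where the $\epsilon_l$ are independent uniform signs. Let $P_b'$ be this law conditioned on $|w|\le k/5$. Since $k\ge20$, Hoeffding's inequality bounds the total variation distance between $P_b$ and $P_b'$ by $2e^{-k/200}$. By symmetry, the conditioning event has the same probability for both values of $b$.

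On that event, $m=(w+k)/2$ lies in $[0.4k,0.6k]$, and
$$\frac{P_1'(w)}{P_{-1}'(w)}=\frac{\binom k{m-1}}{\binom k{m+1}}=\frac{m(m+1)}{(k-m)(k-m+1)}\in\Big[\frac49,\frac94\Big].$$
Hence $G_b=\frac12(3P_b'-P_{-b}')$ is a probability distribution. It can be sampled in expected time $\mathrm{poly}(k)$, and
$$\tfrac34G_b+\tfrac14G_{-b}=P_b',\qquad \tfrac12(G_1+G_{-1})=\tfrac12(P_1'+P_{-1}'). \tag{A.4}$$
This is the usual simulation of two laws with bounded likelihood ratio from a randomized response (Kairouz et al. 2015).

*Step 2: the hybrid distributions.* Consider responses of the form
$$y=\sum_{j=1}^{J+1}2^{-j}\sum_{l=1}^k\sigma_{j,l},\qquad \sigma_{j,l}\in\{-1,1\}.$$
The signs at level $J+1$ are always fresh, meaning uniform and drawn independently for each observation. Order the other $s$ pairs $(j,l)$ by decreasing $j$. In the distribution $\mathcal H_h$, $0\le h\le s$, the first $h$ of these signs are also fresh. Each remaining sign equals $\chi_{a_{j,l}}(\mathbf x)$, where the $a_{j,l}$ are independent uniform vectors shared by all observations.

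Given these vectors, $\mathcal H_0$ is an instance of (1) with errors at most $k2^{-J-1}$. Its coefficients are positive, they sum to at most $k$, and the largest is at least $1/2$. Under $\mathcal H_s$, the response has mean zero and is independent of $\mathbf x$. In all cases, $|y|\le k$.

*Step 3: separating the endpoints.* Run the assumed algorithm for at most $t$ steps on the first $n$ observations. Let $\hat a$ maximize $|\hat\beta_a|$, and reject if no term is returned. Accept if the average of $y\chi_{\hat a}(\mathbf x)$ over the remaining $640k^2$ observations has absolute value at least $1/8$. By Chebyshev's inequality, this average differs from its mean by $1/8$ or more with probability at most $0.1$.

Under $\mathcal H_0$, success of the algorithm implies $|\beta_{\hat a}|\ge1/4$, and the mean is $\beta_{\hat a}$. The acceptance probability is thus at least $\frac23\cdot0.9=0.6$. Under $\mathcal H_s$, the mean is zero, and the acceptance probability is at most $0.1$.

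*Step 4: the test for LPN.* Choose $h$ uniformly from $\{1,\dots,s\}$, and let $(j,l)$ be the $h$th pair. In both $\mathcal H_{h-1}$ and $\mathcal H_h$, all signs at level $j+1$ are fresh. Together with $\sigma_{j,l}$, they contribute
$$2^{-j-1}\Big(2\sigma_{j,l}+\sum_{l'=1}^k\sigma_{j+1,l'}\Big)$$
to the response. For each input pair $(\mathbf x,b)$, draw $w$ from $G_b$ and use $2^{-j-1}w$ in place of this contribution. Generate all other terms as in $\mathcal H_h$, with secret vectors chosen by the test itself. Then apply Step 3.

By (A.4), noisy parity inputs produce a sample within total variation distance $2n'e^{-k/200}$ of $\mathcal H_{h-1}$. Inputs with uniform signs produce a sample within the same distance of $\mathcal H_h$. Averaging over $h$ and telescoping, the advantage is at least
$$\frac{0.6-0.1}{s}-4n'e^{-k/200}.\qquad\blacksquare$$
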